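\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\hfill$\triangle$\end{rem}}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Nef}{\operatorname{Nef}}

\begin{document}
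\title[Nef cone of hypersurfaces in 3-folds]{Nef cone of hypersurfaces\\[5pt] in projective 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the nef cone of a very general surface of sufficiently divisible degree in a projective 3-fold with quotient singularities, outside an arbitrarily small neighborhood of an explicit set of corners. The cone is cut out by the Hodge index quadric and by the effective divisors of the 3-fold. For Picard number two the answer is complete. The result applies to all projective simplicial toric 3-folds.
\end{abstract}
\maketitle

\section{Introduction}

This paper takes up the question that follows the Noether-Lefschetz theorem: once the divisor classes of a very general surface are known, which of them are nef? Let $Y$ be a projective threefold with quotient singularities, for instance a simplicial toric one. Let $H$ be an ample divisor and $S$ a very general surface in $|dH|$, with $d$ large. (``Very general'' means outside countably many proper closed subsets of the parameter space.) Then $S$ and $Y$ have the same real N\'eron-Severi space; see \cite{RS09}, and \cite{BG12} for a Hodge-theoretic criterion in the toric case. A class $\alpha$ which is nef on $S$ satisfies
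\begin{equation}\label{expected}
\alpha^2H\ge 0,\qquad \alpha HE\ge 0\quad\text{for every pseudoeffective class $E$ on $Y$.}
\end{equation}
Call \emph{corners} of this cone the nonzero classes for which the quadratic inequality and a nontrivial linear one are both equalities. We prove that, outside any prescribed conical neighborhood of the corners, the conditions \eqref{expected} are also sufficient, for one value of $d$ and all its multiples (Theorem \ref{main}).

This gives the whole nef cone, and dually the whole cone of curves, when $Y$ has Picard number two. It does so too when every nonzero pseudoeffective class has $E^2H>0$, and then $S$ contains no curve of negative self-intersection. For Picard number at least three, the nef cone of $S$ has an open round piece of boundary whenever the cone \eqref{expected} has one, and in that case $S$ is not a Mori dream space.

It has long been known that the Lefschetz principle fails for ample cones \cite{HLW}. Exact computations have relied on special ambient varieties. The closest to ours are those of Mourougane \cite{Mou} for one-parameter families of hypersurfaces, of Ottem \cite{Ott} for hypersurfaces in $\PP^1\times\PP^n$, including surfaces in $\PP^1\times\PP^2$, and of Burr \cite{Burr} for hypersurfaces of bidegree $(k,k)$ in $\PP^n\times\PP^n$. In these computations the cones are two-dimensional and rational.

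In general the quadric $\alpha^2H=0$ carries a continuum of irrational rays, and all of them have to be treated in one and the same degree. This is a problem of the same kind as Nagata's conjecture. That conjecture, and the maximality of the Seshadri constant of an ample line bundle at many very general points of a surface, were recently proved by OpenAI \cite{OAI1,OAI2}; see also \cite{Tev,Bru,Ito,LU}. Those theorems do not suffice here. When $S$ degenerates, the points that get blown up are the base points of a pencil, which are far from general, and the polarization is a real class varying in an open set. We therefore prove a maximality theorem at the base points of a pencil, uniformly in the polarization (Proposition \ref{pencil}). The basic interpolation step uses the mechanism of \cite{OAI1}, in a tropical form close to Bruce's \cite{Bru}, with a graph of genus three in place of a cycle. We also use Dumnicki's cutting of polygons \cite{Dum} and a variant of the differential Horace method \cite{AH}. All the interpolation statements that we need are proved below.

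Section \ref{background} fixes the notation and treats the classes with $\alpha^2H>0$, by an infinitesimal argument of the type used in \cite{Ein,Xu,Voi}. Section \ref{interp} is devoted to interpolation, first at general points and then at the base points of a pencil.

In Section \ref{nefcone} we degenerate $S$ to the union of a blown-up pencil and a surface in a product $T\times\PP^1$, and deduce the main theorem. We end with the toric case. We do not know whether the neighborhood of the corners can always be dispensed with, and we give no bound on $d$.

\section{Hypersurfaces in projective threefolds}\label{background}

We work over the complex numbers. Our reference for positivity is \cite{Laz}.

\subsection{Preliminaries and notation}
An \emph{orbifold} is a variety with quotient singularities. It is normal, and a fixed multiple of each of its Weil divisors is Cartier. A general member of a very ample linear system on a projective orbifold is again an orbifold. We write $N^1$ for the real N\'eron-Severi space, equipped with some norm, and $\rho$ for its dimension. Pullbacks and restrictions of classes are often left implicit. A statement holds for \emph{sufficiently divisible} $d$ if it holds for all positive multiples of some positive integer.

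Throughout, $Y$ is a projective orbifold of dimension three and $\cE\subset N^1(Y)$ is its pseudoeffective cone. If $H$ is an ample $\Q$-divisor, the form $(\alpha,\beta)\mapsto\alpha\beta H$ has signature $(1,\rho(Y)-1)$.

\begin{defin}\label{cones}
We set
\begin{align*}
\cP_H&=\{\alpha\in N^1(Y):\ \alpha^2H\ge0,\ \alpha H^2\ge 0\},\\
\cN_H&=\{\alpha\in\cP_H:\ \alpha HE\ge0\ \text{for all}\ E\in\cE\}.
\end{align*}
A nonzero class $\alpha\in\cN_H$ with $\alpha^2H=0$ is a \emph{corner} if $\alpha HE=0$ for some nonzero $E\in\cE$, and is \emph{round} otherwise.
\end{defin}

The following form of semicontinuity will be used repeatedly.

\begin{lemma}\label{special}
Let $\mathcal X\to B$ be a projective morphism with $B$ irreducible, and consider any set of real combinations of finitely many line bundles on $\mathcal X$. If all of them are nef on one fiber, then all of them are nef on a very general fiber.
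\end{lemma}

\begin{proof}
Add a relatively ample line bundle to the list. The given classes are limits of rational combinations that are ample on the given fiber. There are countably many of these, and ampleness is an open condition on $B$.
\end{proof}

\begin{thm}\cite{RS09}\label{NL}
If $H$ is very ample, $d\gg0$ and $S\in|dH|$ is very general, then the restriction $Cl(Y)\to Cl(S)$ is an isomorphism.
\end{thm}

In this situation we identify $N^1(S)$ with $N^1(Y)$.

\subsection{Curves on a very general hypersurface}

\begin{lemma}\label{xu}
Let $H$ be very ample, $d\gg0$ and $S\in|dH|$ very general. Let $C\subset S$ be an irreducible curve. Either the class of $C$ in $Y$ is a positive multiple of $HE$ for some prime divisor $E\subset Y$, or $(C+H)\cdot C\ge0$ on $S$.
\end{lemma}

\begin{proof}
Let $V=H^0(Y,dH)$. The universal surface $\mathcal S\subset Y\times V$ is a vector bundle over $Y$, whose fiber $V_y$ consists of the sections vanishing at $y$. The relative Hilbert scheme has countably many components. Hence $C$ is a fiber of a prime divisor $\mathcal C\subset\mathcal S_B$, flat over $B$, where $B\to V$ is \'etale and $B$ is irreducible. As $\mathcal S_B$ is an orbifold, some multiple $k\mathcal C$ is Cartier. Both alternatives are numerical, so we may replace $C$ by a general fiber.

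If $\mathcal C$ does not dominate $Y$, the closure of its image is a prime divisor $E$, and $C=E\cap S$ by Bertini's theorem.

Otherwise, at a general point of $\mathcal C$, lying over $y\in Y$, the space $V_y$ is not tangent to $\mathcal C$. This space is spanned by products $\ell g$, with $\ell\in H^0(H)$ vanishing at $y$ and $g\in H^0((d-1)H)$. Choose such a product not tangent to $\mathcal C$, and $\ell'\in H^0(H)$ with $\ell'(y)\ne0$. Then
$$\theta=\ell'\,\partial_{\ell g}-\ell\,\partial_{\ell' g}$$
is a vector field with values in $\cO(H)$, tangent to $\mathcal S_B$ and not to $\mathcal C$. If $\varphi$ is a local equation of $k\mathcal C$, then $\theta\varphi/\varphi$ has a simple pole along $\mathcal C$ and no other pole. So $(\theta\varphi/\varphi)^k\varphi$ is regular and not identically zero on $\mathcal C$. The restrictions of these expressions to $\mathcal C$ glue to a nonzero section of $\cO_{\mathcal C}(k\mathcal C+kH)$. This gives the second alternative.
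\end{proof}

\begin{prop}\label{inside}
Let $H$ be an ample $\Q$-divisor, and $\cK$ a compact subset of $\cN_H$ on which $\alpha^2H>0$. For sufficiently divisible $d$, every class in $\cK$ is nef on a very general $S\in|dH|$. In particular, a given class in the interior of $\cN_H$ is ample on such a surface.
\end{prop}

\begin{proof}
We may take $H$ very ample. Suppose $\alpha\cdot C<0$ for some $\alpha\in\cK$ and some irreducible curve $C\subset S$. By Theorem \ref{NL}, $C$ is linearly equivalent to the restriction of a Weil divisor $D$. The first alternative of Lemma \ref{xu} is excluded, so $D^2H\ge-DH^2$.

By the Hodge index theorem and compactness, there is $c>0$, depending only on $\cK$, such that $\alpha HD\le0\le DH^2$ implies $D^2H\le-c\|D\|^2$. Thus $\|D\|$ is bounded independently of $d$. Fix $k$ such that $kD$ is always Cartier. The line bundles $\cO(kD)$ lie in finitely many numerical classes.

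Since $Y$ is normal, $H^1(Y,kD-dH)=0$ for $d\gg0$ by the Enriques-Severi-Zariski lemma. The bound on $d$ depends only on the numerical class of $kD$, as one sees by using Fujita's vanishing theorem in place of Serre's in the usual proof. The section defining $kC$ then lifts to $Y$. So $kD$ is effective and $\alpha HD\ge0$, a contradiction.
\end{proof}

\begin{lemma}\label{square}
If $\alpha\in\cN_H$ is round, there is a Cartier divisor $G$ with $\alpha^2G>0$.
\end{lemma}

\begin{proof}
Otherwise $\alpha^2G=0$ for all $G$. For $\epsilon>0$ the class $\alpha+\epsilon H$ then has positive cube, and it lies in the interior of $\cN_H$. So $\alpha$ is a limit of rational classes $\beta$ with these two properties.

Such a $\beta$ is ample on some ample surface $T\subset Y$, by Proposition \ref{inside}. We argue as in \cite{Kur}. For $k$ large and divisible, Fujita vanishing gives $H^1(T,k\beta+jT)=0$ for all $j\ge0$. Hence $H^2(Y,k\beta)$ injects into $H^2(Y,k\beta+jT)$, which vanishes for $j\gg0$. It follows that $h^0(k\beta)\ge\chi(k\beta)$, so $\beta$ is big. Thus $\alpha\in\cE$, and the choice $E=\alpha$ shows that $\alpha$ is a corner.
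\end{proof}

\section{Interpolation on surfaces}\label{interp}

In this section $T$ is a projective orbifold surface. Points and curves are chosen in its smooth locus, and $E_i$ denotes the exceptional curves of a blow-up.

\begin{lemma}\label{criterion}
Let $\alpha=\sum a_jB_j$, with $a_j>0$ and $B_j$ very ample. Let $Z\subset T$ consist of $r$ points, and put $t=\sqrt{\alpha^2/r}$. Suppose that for every integer $k>0$ no nonzero section of $\sum\lfloor ka_j\rfloor B_j$ has multiplicity $>kt$ at all points of $Z$. Then $\beta=\alpha-t\sum E_i$ is nef on the blow-up of $Z$.
\end{lemma}

\begin{proof}
We have $\beta^2=0$. If $\beta\cdot C<0$ for a curve $C$, then for small $\epsilon>0$ the class $\beta-\epsilon C$ has positive square and positive degree, so $\beta$ is big. The same is true of $\sum a_j'B_j-t'\sum E_i$ for nearby rational numbers $a_j'<a_j$, $t'>t$. This contradicts the hypothesis.
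\end{proof}

\subsection{Limits of sections}
Let $\K$ be the field of Hahn series over $\C$ in a variable $\tau$, with real exponents. It is complete and algebraically closed. We write $\val$ for its valuation and a bar for reduction to $\C$.

Let $V$ be a finite-dimensional space of sections. The condition that no nonzero element of $V$ has prescribed multiplicities at given points is the nonvanishing of a minor. \emph{To verify it for the general member of an irreducible family of configurations, it is enough to verify it for one member defined over $\K$.} We use this without further comment.

Let $B\subset T$ be a smooth irreducible curve, and $V\subset H^0(T,D)$ with $D$ Cartier. Choose a basis $s_\beta$ of $V$ adapted to the filtration by the order of vanishing along $B$. Let $\mu_\beta=\ord_Bs_\beta$, and let $\sigma_\beta\in H^0(B,D-\mu_\beta B)$ be the leading coefficient of $s_\beta$. We normalize a nonzero $s=\sum c_\beta s_\beta\in V\otimes\K$ by $\min\val c_\beta=0$, so that $\bar s\ne0$, and set
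$$\nu(s)=\min_\beta(\val c_\beta+\mu_\beta),\qquad
\ini(s)=\sum_\beta\overline{c_\beta\tau^{\mu_\beta-\nu(s)}}\ \sigma_\beta\,w^{\mu_\beta}.$$
Here $w$ is the fiber coordinate on the normal bundle of $B$.

\begin{lemma}\label{limit}
One has $\ini(s)\ne0$ and $\deg_w\ini(s)\le\nu(s)\le\ord_B\bar s$. Let $(x,y)$ be local coordinates with $B=\{y=0\}$. If $s$ has multiplicity $>m$ at a $\K$-point where $(x,y/\tau)$ reduces to $(x_0,w_0)$, then $\ini(s)$ has multiplicity $>m$ at $(x_0,w_0)$.
\end{lemma}

\begin{proof}
The first assertions follow from the definitions. For the last, note that $\ini(s)$ is the reduction of $\tau^{-\nu(s)}s(x,\tau w)$.
\end{proof}

The same holds over any algebraically closed ground field of characteristic zero.

\subsection{Full polygons}

\begin{defin}
Let $Q\subset\R^2$ be a convex polygon, and let $k,t>0$ be real. A finite subset $Z$ of the torus \emph{$t$-fills $Q$ in degree $k$} if no nonzero Laurent polynomial with exponents in a translate of $kQ$ has multiplicity $>kt$ at all points of $Z$. The polygon is \emph{$t$-full} if $r=2\area(Q)/t^2$ is an integer and, for each $k$, $r$ general points $t$-fill it in degree $k$.
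\end{defin}

Fullness is invariant under $GL_2(\Z)$ and under rescaling $Q$ and $t$ together. The next lemma is a form of the cutting method of \cite{Dum}.

\begin{lemma}\label{cut}
Let $\lambda\in\Z^2$, and let $Q^-$ and $Q^+$ be the parts of $Q$ where $\langle\lambda,\cdot\rangle\le\lambda_0$ and $\langle\lambda,\cdot\rangle\ge\lambda_0$. Suppose that $Z^\pm$ $t$-fills $Q^\pm$ in degree $k$. Let $Z\subset(\K^*)^2$ be such that $Z$ contains lifts of the points of $Z^-$, and $\tau^\lambda Z$ contains lifts of those of $Z^+$. Then $Z$ $t$-fills $Q$ in degree $k$. In particular, $Q$ is $t$-full if $Q^-$ and $Q^+$ are.
\end{lemma}

\begin{proof}
After translating $Q$, let $F=\sum c_mx^m$ have exponents in $kQ$ and multiplicity $>kt$ on $Z$. Scale $F$ so that the minimum of
$$\val c_m-\max(0,\langle\lambda,m\rangle-k\lambda_0)$$
is zero. If it is attained in $kQ^-$, then $\bar F$ is nonzero and has exponents in $kQ^-$. Otherwise the reduction of $\tau^{k\lambda_0}F(\tau^{-\lambda}x)$ is nonzero and has exponents in $kQ^+$. Either case contradicts the hypothesis.
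\end{proof}

The following is the interpolation on a triangle used in \cite{OAI1,Tev}.

\begin{lemma}\label{triangle}
Let $\Delta$ be a triangle of area $ab/2$ whose projection to the first axis has length $a$. A nonzero Laurent polynomial $R(X,W)$ with exponents in $\Delta$ can be written as $(W-1)^nR'$, where $R'(X,1)$ is nonzero and has at most $a(1-n/b)$ zeros in $\C^*$, counted with multiplicity.
\end{lemma}

\begin{proof}
Take $n$ maximal. Every nonzero coefficient of a power of $X$ in $R$ is divisible by $(W-1)^n$, so it comes from a vertical slice of $\Delta$ of length at least $n$. The abscissas of these slices form an interval of length $a(1-n/b)$.
\end{proof}

A \emph{standard triangle of size $a$} is an image of $\{u,v\ge0,\ u+v\le a\}$ under $GL_2(\Z)$ and translations. Lengths along its sides are measured in primitive lattice vectors. We fix $\epsilon_0=1/20$.

\begin{prop}\label{twocorners}
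Let $Q$ be obtained from a standard triangle of size $a$ by cutting off at most two vertices, each by a segment whose endpoints are at distance at most $\epsilon_0a$ from the vertex. If $t\le\epsilon_0a$ and $2\area(Q)/t^2$ is an integer, then $Q$ is $t$-full.
\end{prop}

\begin{proof}
We take $a=1$. Let $p_1,p_2\in\PP^2$ be the torus-fixed points corresponding to the two vertices, and let $a_i\le b_i$ be the lengths cut off the sides. Let $v_i$ be the monomial valuation at $p_i$ that gives weights $1/a_i$ and $1/b_i$ to the corresponding toric coordinates $x_i,y_i$. If the $i$-th vertex is not cut, we put $a_i=1/10$, $b_i=0$, and omit all conditions at $p_i$, as well as the point $\xi_i$ below. We shall prove:

\smallskip
$(*)$ \emph{If $a_i,b_i,t\le1/10$ and $a_1b_1+a_2b_2+rt^2=1$, then no nonzero form $F$ of degree $k$ has $v_i(F)>k$ for $i=1,2$ and multiplicity $>kt$ at $r$ general points.}
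\smallskip

This implies the proposition. Indeed, a polynomial violating fullness in degree $k_0$ has multiplicities at least $k_0t'$ for some $t'>t$. Its $n$-th power gives a form of degree $nk_0+O(1)$ with $v_i\ge nk_0-O(1)$. For large $n$ this contradicts $(*)$, applied with the cuts slightly decreased and $t$ correspondingly increased.

\smallskip\noindent\emph{Step 1: a metric graph.}
Consider the complete graph on $1,2,3,4$, with edges oriented towards the larger index. Mark interior points $\xi_1,\xi_2,\xi_3$ on the edges $12$, $13$, $34$. Put $a_i'=a_i(1-4b_i)$ and let $0<z<1$. We define a function $\Phi$ with values $0,1,2,2$ at the vertices, values $\frac12,\frac12,3$ at the marked points, and the following slopes. On a marked edge we list the slopes before and after the mark.
$$\begin{array}{c|l@{\qquad}c|l}
12& a_1,\ \ a_1' & 23& z\\
13& a_2,\ \ a_2' & 24& 1+a_1'-z\\
14& 1-a_1-a_2 & 34& 1+a_2'+z,\ \ -(3-a_1-a_2+a_1'-z)
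\end{array}$$
These data determine positive edge lengths $l_{ij}$ and the positions of the marks. At each of the four vertices the outgoing slopes of $\Phi$ add up to $1$.

Let $\sigma_i^->\sigma_i^+$ be the slopes before and after $\xi_i$, and let $\Delta_i$ be the triangle with vertices $(\sigma_i^\pm,0)$ and $(0,\frac14)$. For $i=1,2$ it has area $a_ib_i/2$, and its projection to the first axis has length $a_i$. The triangle $\Delta_3$ has area $rt^2/2$. For an integer $q\ge12$, its image under the primitive linear form $(m,j)\mapsto m-qj$ has length $1+a_2'+z+q/4$. Since $rt>9$, we can choose $q$ and $z$ so that this length is $rt$.

\smallskip\noindent\emph{Step 2: a quartic curve.}
Take four general linear forms $\ell_1,\dots,\ell_4$ over $\C$, and a fifth one $\ell$ that does not vanish at the six nodes of their union. Let $B$ be the curve over $\K$ with equation
$$G=\ell_1\ell_2\ell_3\ell_4+\sum_{i<j}\tau^{l_{ij}}\prod_{h\ne i,j}\ell_h^2=0.$$
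Near the node $\ell_i=\ell_j=0$, the Morse lemma brings this equation to the form $xx'=\tau^{l_{ij}}$. So $B$ is smooth and its skeleton is the graph of Step 1. Each edge corresponds to an annulus, with a coordinate $x$ whose valuation $\eta$ is the distance from the initial vertex.

A nonzero section $s$ of $\cO_B(e)$ defines a continuous piecewise linear function $h_s$ on the graph. On an edge, write $s/\ell^e=\sum c_mx^m$; then $h_s(\eta)=\min(\val c_m+m\eta)$, which is concave. At a vertex, the outgoing slopes are the orders at the three nodes of the normalized reduction of $s$ to the corresponding line (the slope formula, \cite[Thm.~5.15]{BPR}). That reduction is a rational section of $\cO(e)$ with no poles away from the nodes, so these slopes add up to at most $e$.

It follows that $h_s-e\Phi$ is locally constant near any unmarked point where it attains its minimum. Therefore
\begin{equation}\label{minimum}
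\text{$h_s-e\Phi$ attains its minimum at one of the $\xi_i$.}
\end{equation}

Let $w$ be the fiber coordinate of the normal bundle $\cO_B(4)$ in the frame $\ell^4$. If $\xi_i$ is at position $\eta_i$, we use near it the coordinates
$$X=\tau^{-\eta_i}x,\qquad W=\tau^{-4\Phi(\xi_i)}w.$$
For $i=1,2$ choose a point $(q_i,w_i)$ of the normal bundle at which $(X,W)$ reduces to $(1,1)$. We can do this so that the line $q_1q_2$ is transverse to $B$. At $\xi_3$, make a monomial change of coordinates $(X,W)\mapsto(X',W')$ such that the exponent of $X'$ in $X^mW^j$ is $m-qj$. Choose $r$ points with $W'=1$ and distinct values $X'\in\C^*$.

\smallskip\noindent\emph{Step 3: the contradiction.}
Suppose that $(*)$ fails in degree $k$. Then a form $F$ as in $(*)$ exists over every extension field, for every position of the coordinate triangle and of the $r$ points. We apply Lemma \ref{limit} over the ground field $\K$, with a new parameter $\tau'$. Let the $r$ points tend to $B$ with the chosen $r$ normal vectors. Move the triangle so that $p_i$ tends to $q_i$ with $G/\ell^4=\tau'w_i$, and so that the sides through $p_i$ tend to lines transverse to $B$.

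Since $1/a_i\ge1/b_i$, the valuation $v_i$ is also monomial, with the same weights, in the coordinates $x_i$ and $G/\ell^4-\tau'w_i$. We obtain a nonzero expression
$$\ini(F)=\sum_js_jw^j,\qquad s_j\in H^0(B,\cO(k-4j)).$$
It has multiplicity $>kt$ at the $r$ chosen points. At $(q_i,w_i)$ it has order $>k$ for the weights $1/a_i$ on a local parameter of $B$ and $1/b_i$ on $w-w_i$.

Scale $\ini(F)$ so that the least of the minima of the functions $h_{s_j}-(k-4j)\Phi$ is zero. By \eqref{minimum} it is attained at some $\xi_i$. In the coordinates $(X,W)$ at this point, $\tau^{-k\Phi(\xi_i)}\ini(F)/\ell^k$ reduces to a nonzero Laurent polynomial $R$. If $X^mW^j$ occurs in $R$, then $h_{s_j}-(k-4j)\Phi$ has a minimum at $\xi_i$, and $m$ lies between the two slopes of $h_{s_j}$ there. Hence
$$(k-4j)\sigma_i^+\le m\le(k-4j)\sigma_i^-,$$
that is, $R$ has exponents in $k\Delta_i$. It also inherits the vanishing conditions near $\xi_i$.

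If $i=1,2$, Lemma \ref{triangle} shows that the expansion of $R$ at $(1,1)$ contains a monomial $(X-1)^m(W-1)^n$ with $m/a_i+n/b_i\le k$. If $i=3$, the same lemma in the coordinates $(X',W')$, with $(a,b)=(krt,kt)$, shows that $R$ has multiplicity at most $n+(kt-n)=kt$ at one of the $r$ points. Both conclusions are impossible.
\end{proof}

\subsection{Very general points}
For a single ample line bundle the next statement is the theorem of \cite{OAI2}. We need it for real classes, with one value of $r$ for an open set of them.

\begin{prop}\label{points}
Let $\alpha_0\in N^1(T)$ be ample. There are a neighborhood $U$ of $\alpha_0$ and an integer $r_0$ such that, on the blow-up of $T$ at $r\ge r_0$ very general points, $\alpha-\sqrt{\alpha^2/r}\,\sum E_i$ is nef for all $\alpha\in U$.
\end{prop}

\begin{proof}
\emph{Step 1: a basis of $N^1(T)$.}
We choose very ample curves $B_1,\dots,B_\rho$ forming a basis. For $\alpha=\sum a_jB_j$ we put
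$$D_j=\sum_{i\ge j}a_iB_i,\qquad N_j=B_j^2,\qquad l_j=D_{j+1}\cdot B_j\quad(l_\rho=0).$$
We require that all $\alpha$ in a neighborhood of $\alpha_0$ have positive coefficients and satisfy
\begin{equation}\label{shape}
a_j<l_j<\epsilon_0N_ja_j/2\qquad(j<\rho).
\end{equation}
To arrange this, complete $\alpha_0$ to a basis by ample classes $\gamma_2,\dots,\gamma_\rho$. For small $\delta>0$, the decomposition of $\alpha_0$ whose $j$-th summand is $\delta^{j-1}\gamma_j$ for $j\ge2$ satisfies the right-hand inequalities. These persist when the rays of the summands are replaced by nearby rational rays. Taking the $B_j$ far out on these rays gives the left-hand inequalities.

We take the $B_j$ smooth and irreducible, with normal crossings. Fix points $p_j\in B_j\cap B_{j+1}$ for $j<\rho$, and a general point $p_\rho\in B_\rho$. Let $U$ be a small compact neighborhood of $\alpha_0$, let $\alpha\in U$, and put $t=\sqrt{\alpha^2/r}$. Write
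$$D_j^2=(r_j+\theta_j)t^2,\qquad r_j\in\Z,\quad0\le\theta_j<1.$$
Thus $r_1=r$ and $\theta_1=0$. It suffices to treat a countable dense set of classes $\alpha$, so we assume $\theta_j>0$ for $j\ge2$.

\smallskip\noindent\emph{Step 2: some full polygons.}
Let $Q_j$ be the part of the trapezoid $\{(i,u):0\le u\le a_j,\ 0\le i\le l_j+N_ju\}$ on which
\begin{align}
u&\ge(1-\theta_{j+1})(t-i)&&\text{if }j<\rho,\label{first}\\
i&\le l_j+N_ju-\theta_j(t-a_j+u)&&\text{if }j>1.\label{second}
\end{align}
For small $t$ each inequality cuts off one vertex. The number $2\area(Q_j)/t^2$ equals $r_j-r_{j+1}-1$ for $j<\rho$, and $r_\rho$ for $j=\rho$. We claim that $Q_j$ is $t$-full once $t$ is small, uniformly on $U$. We drop the index $j$ from $a_j$, $l_j$, $N_j$.

For $j<\rho$, put $e=(l-a)/(N+2)$, so that $0<e<\epsilon_0a/2$ by \eqref{shape}. Cut along the lines
$$i=a+(\sigma+2)e+\sigma u,\qquad\sigma=-1,0,\dots,N-1.$$
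Each piece is a standard triangle of size $a+e$, with a triangle of size $e$ removed at one vertex. The first and last pieces may have a second vertex cut off, by \eqref{first} or \eqref{second}. Translate the lines one after another by $O(t^2)$, so that all pieces have area in $\frac12t^2\Z$. Then Proposition \ref{twocorners} and Lemma \ref{cut} apply.

For $j=\rho$, choose $u_0>0$, of order $t^2$, with $(a-u_0)^2\in t^2\Z$. Cut along $i=\sigma(u-u_0)$ for $\sigma=1,\dots,N-1$. This produces $N-1$ standard triangles of size $a-u_0$ and one more piece. The latter is a standard triangle with a vertex cut off by the line $i=0$, at distance $O(t^2)$, and possibly another cut off by \eqref{second}. We conclude as before.

\smallskip\noindent\emph{Step 3: induction on $j$.}
We verify the hypothesis of Lemma \ref{criterion}. Replacing $a_j,t$ by $ka_j,kt$, we may assume $k=1$. Put $n_j=\lfloor a_j\rfloor$, and let $b_j$ be an equation of $B_j$. Let $V_j$ be the space of sections of $\sum_{i\ge j}n_iB_i$ which, if $j>1$, involve at $p_{j-1}$ only monomials $b_j^ib_{j-1}^v$ with $v\ge\theta_j(t-i)$. We show by descending induction that \emph{no nonzero element of $V_j$ has multiplicity $>t$ at $r_j$ general points}. The case $j=1$ is what we want.

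Let $W_j$ be the space of sums $\sum_{u=0}^{n_j}\sigma_uw^{n_j-u}$ on the normal bundle of $B_j$, subject to two conditions. First, each nonzero $\sigma_u$ is the leading coefficient of an element of $V_j$ of order $n_j-u$ along $B_j$. Second, if $j<\rho$, its order $i$ at $p_j$ satisfies \eqref{first}.

Such a $\sigma_u$ has degree at most $l_j+N_ju$. If $j>1$, it vanishes at $p_{j-1}$ to order at least $\theta_j(t-a_j+u)$. So $(i,u)\in Q_j$. Let $x$ be a parameter of $B_j$ at $p_j$. Under $x\mapsto\tau x$, a basis of $W_j$ with distinct leading terms degenerates to monomials $x^iw^{n_j-u}$ with $(i,u)\in Q_j$. By Step 2 there is a set $Z_j$ of $2\area(Q_j)/t^2$ points of the normal bundle at which no nonzero element of $W_j$ has multiplicity $>t$.

We now choose $r_j$ points of $T(\K)$. Some of them tend to $B_j$ with normal vectors $Z_j$, as in Lemma \ref{limit}. If $j=\rho$ there are no others. In that case every nonzero $s\in V_\rho\otimes\K$ has $\ord_{B_\rho}\bar s\le n_\rho$, hence $\ini(s)\in W_\rho$, and we are done.

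If $j<\rho$, put $\theta=\theta_{j+1}$ and use the coordinates $(x,y)=(b_{j+1},b_j)$ at $p_j$. We add $r_{j+1}$ general complex points and the single point $(x,y)=(0,\tau^{1-\theta})$. Suppose that a normalized $s\in V_j\otimes\K$ has multiplicity $>t$ at all these points. By the condition at the last point and Weierstrass division,
$$s=\sum_ix^ig_i(y),\qquad g_i=(y-\tau^{1-\theta})^{m_i}h_i,\qquad m_i=\max(0,\lceil t-i\rceil),$$
where $h_i$ has coefficients of nonnegative valuation. For $g=\sum c_\mu y^\mu$ put $\nu(g)=\min(\val c_\mu+\mu)$. Then
$$\nu(s)\le\nu(g_i)=(1-\theta)m_i+\nu(h_i).$$

Assume first that $\nu(s)>n_j$. If $\bar g_i$ is nonzero, of order $\mu$, then $\bar h_i$ has order $\mu-m_i$, so that $\nu(h_i)\le\mu-m_i$. This gives $\mu-n_j>\theta m_i$. Hence $\bar s/b_j^{n_j}$ is a nonzero element of $V_{j+1}$ with multiplicity $>t$ at $r_{j+1}$ general points, against the induction hypothesis.

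Assume now that $\nu(s)\le n_j$. If $x^iw^\mu$ occurs in $\ini(s)$, then $\nu(g_i)=\nu(s)$. Since $1-\theta<1$, the term $y^\mu$ of $h_i$ attains $\nu(h_i)$. So $\mu\le\nu(h_i)\le n_j-(1-\theta)m_i$, and $u=n_j-\mu$ is nonnegative and satisfies \eqref{first}. Thus $\ini(s)\in W_j$, against the choice of $Z_j$.
\end{proof}

\subsection{Base points of a pencil}
We begin with pencils in the plane. For $c>1$ put $a=c-\sqrt{c^2-1}$, and consider the two polygons of area $\frac12$
$$P=\{u,v\ge0,\ u+v\le1\},\qquad Q_c=\{u\ge0,\ 0\le v\le a,\ u+v\le c\}.$$

\begin{lemma}\label{plane}
Every sufficiently large real number has a neighborhood $I$ with the following property. For sufficiently divisible $n$, for each $c\in I$ and each $k>0$, the base points of a general pencil of plane curves of degree $n$ $(1/n)$-fill $Q_c$ in degree $k$.
\end{lemma}

\begin{proof}
Let $P'$ be a polygon such that $nP'$ has integral vertices. Say that $(P',Q')$ is \emph{matched} if, for each $k$, some pencil of Laurent polynomials with exponents in $nP'$ has a set of simple base points in the torus which $(1/n)$-fills $Q'$ in degree $k$. The general such pencil then has the same property.

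Suppose that $P'$ and $Q'$ are cut by parallel lines $\langle\lambda,\cdot\rangle=\lambda_1$ and $\langle\lambda,\cdot\rangle=\lambda_0$ into two matched pairs. Then $(P',Q')$ is matched. Indeed, take a general pencil and multiply the coefficients of $x^m$ by $\tau^{\max(0,\langle\lambda,m\rangle-n\lambda_1)}$. Before and after the substitution $x\mapsto\tau^{-\lambda}x$, it reduces to general pencils for the two pieces. Their simple base points lift, and Lemma \ref{cut} applies.

Fix an integer $N$ with $|N-c^2/2|\le2$ for all $c\in I$. The line $u+Nv=(N+1)/2$ cuts off $P$ an upper triangle $P_1$. The line $u=\frac12$ divides the rest into a trapezoid $P_2$ and a triangle $P_3$. Cut $Q_c$ in the same order, by parallel lines, into pieces $Q^1,Q^2,Q^3$ with $\area(Q^i)=\area(P_i)$. Consider the lattices
$$\Lambda_1=\Z\Big(\frac12,-\frac1{2N}\Big)+\Z\Big(-\frac1{2N},\frac1{2N}\Big),\qquad
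\Lambda_2=\Lambda_3=\Z\Big(\frac12,0\Big)+\Z\Big(0,\frac1{2N}\Big).$$
In these bases, and up to translation, $P_i$ is a lattice polygon lying between two adjacent lattice lines. Twice its area is $r_i=N$, $2N+1$, $N$ for $i=1,2,3$.

We note that $r_i$ general points of the torus with character lattice $\Lambda_i$ are the base points of a pencil with polygon $P_i$. The polynomials in question have the form $f(y)+g(y)x$, and they form a space of dimension $r_i+2$. The base points of a general pencil correspond to the $r_i$ simple roots of $f_0g_1-f_1g_0$. They determine the pencil, because $f_0$ and $g_0$ are coprime and of maximal degrees. Since pencils depend on $2r_i$ parameters, their base points are general.

Next we describe $Q^i$ in the basis of $\Lambda_i$ as $c\to\infty$, using $a\sim1/(2c)$. The polygon $Q^2$ is a rectangle with sides asymptotic to $c$ and $c/2$. The polygons $Q^1$ and $Q^3$ are trapezoids with the normal fan of the Hirzebruch surface $\mathbb F_1$. Their parallel sides are asymptotic to $c/4$ and $3c/4$, and their height to $c/2$. Thus the polygons $Q^i/c$ define classes converging to fixed ample classes on $\PP^1\times\PP^1$ and $\mathbb F_1$, while $r_i\to\infty$. By Proposition \ref{points}, for large $c$ the class of $Q^i$ minus $r_i$ very general exceptional curves is nef, of square zero. So $Q^i$ is $1$-full with respect to $\Lambda_i$.

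Finally, let $n$ be such that $n\Lambda_i\subset\Z^2$ and $nP_i$ has integral vertices. The inclusion defines an isogeny of tori, of some degree $e$. Pull back a general pencil with polygon $nP_i$ in the lattice $n\Lambda_i$. Suppose that a nonzero $F$, with exponents in a translate of $kQ^i$, had multiplicity $>k/n$ at the base points of the pullback. Its norm would have exponents in a translate of $(ek/n)\,nQ^i$ and multiplicity $>ek/n$ at $r_i$ general points, against fullness. So the three pairs $(P_i,Q^i)$ are matched, and therefore so is $(P,Q_c)$.
\end{proof}

\begin{prop}\label{pencil}
Let $H$ be an ample $\Q$-divisor on $T$, and let $A_0\ne H$ be an ample class in $N^1(T)$ with $A_0^2=H^2$. There is a neighborhood $U$ of $A_0$ in the quadric $\{A^2=H^2\}$ with the following property. For sufficiently divisible $d$, on the blow-up of $T$ at the base points of a very general pencil in $|dH|$, the class $A-\frac1d\sum E_i$ is nef for all $A\in U$.
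\end{prop}

\begin{proof}
Write the classes near $A_0$ as $A=\sum a_jB_j$, with $a_j>0$ and fixed very ample $B_j$. Fix $r$ for which Proposition \ref{points} holds near $A_0$ and at $H$. Let $T'$ be the blow-up of $T$ at $r$ very general points $p_i$, and let $E'$ be the sum of the exceptional curves. For rational $\epsilon>0$ with $r\epsilon^2<H^2$ put
$$H'=H-\epsilon E',\qquad A'=A-\epsilon E',\qquad
c=\frac{A'\cdot H'}{H'^2}=1+\frac{A\cdot H-H^2}{H^2-r\epsilon^2}.$$
The class $H'$ is ample, by Proposition \ref{points} and Nakai's criterion, and $A'^2=H'^2$. With $a=c-\sqrt{c^2-1}$ the class
\begin{equation}\label{top}
A'-aH'=(A-aH)-(1-a)\epsilon E'
\end{equation}
has square zero.

The Hodge index theorem gives $A_0\cdot H>H^2$. So, for $A=A_0$, we have $c\to\infty$ and $a\to0$ as $r\epsilon^2\to H^2$. We can therefore fix $\epsilon$, and then $U$, such that for all $A\in U$ the class \eqref{top} is nef by Proposition \ref{points}, and $c$ lies in a fixed interval $I$ as in Lemma \ref{plane}.

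Fix $m$ such that $mH'$ is very ample, and let $d=mn$ with $n$ sufficiently divisible. Fix $A\in U$ and an integer $k>0$, and put
$$D=\sum\lfloor ka_j\rfloor B_j,\qquad D'=D-\lceil k\epsilon\rceil E'.$$

\smallskip\noindent\emph{Step 1. No nonzero section of $D'$ has multiplicity $>k/d$ at the base points of a general pencil in $|dH'|$.}

Take general sections $g_0,g_1,\gamma$ of $mH'$, and let $\Gamma=\{\gamma=0\}$. The map $(g_0:g_1)\colon\Gamma\to\PP^1$ has degree $e=m^2H'^2$. It extends to a finite map $\pi$, of the same degree, from the normal bundle of $\Gamma$ to the total space of $\cO_{\PP^1}(1)$. Let $\phi_0,\phi_1$ be general ternary forms of degree $n$, with common zeros $Z$ in the torus. We use the pencil over $\K$ spanned by the $\phi_i(g_0,g_1,\gamma/\tau)$. Its base points are simple, and they tend to $\Gamma$ with normal vectors $\pi^{-1}(Z)$.

Suppose that a normalized section $s$ of $D'$ over $\K$ has multiplicity $>k/d$ at these points. If $j=\ord_\Gamma\bar s$, then $kA'-jmH'$ is effective. Intersecting with the nef class \eqref{top} gives
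$$(ka-jm)(c-a)H'^2\ge0.$$
By Lemma \ref{limit}, $\deg_w\ini(s)\le ka/m$. So the norm of $\ini(s)$ under $\pi$ has degree at most $eka/m$ in $w$. Its coefficient of $w^J$ is a polynomial of degree at most $D'\cdot\Gamma-J\le ekc/m-J$. Thus the norm is nonzero and has exponents in $(ek/m)Q_c$. It has multiplicity $>ek/d=(ek/m)/n$ on $Z$, which contradicts Lemma \ref{plane}.

\smallskip\noindent\emph{Step 2. No nonzero section of $D$ has multiplicity $>k/d$ at the base points of a general pencil in $|dH|$.}

Let $f_0,f_1$ span a general pencil in $|dH'|$, and view them as sections of $dH$. At each $p_i$ their leading terms are general binary forms $G_0,G_1$ of degree $q=d\epsilon$. Choose a section $h$ of $dH$ not vanishing at any $p_i$. We use the pencil spanned by $f_0-\tau^qh$ and $f_1-\tau^qh$. Its base points include lifts of those of the pencil on $T'$. Near $p_i$, after dividing the local coordinates by $\tau$, it also has $q^2$ simple base points reducing to the solutions of $G_0=G_1=h(p_i)$.

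Suppose that a normalized section $s$ of $D$ has multiplicity $>k/d$ at all these points. In the rescaled coordinates at $p_i$, a scalar multiple of $s$ reduces to a nonzero polynomial of degree at most $\operatorname{mult}_{p_i}\bar s$. This polynomial has multiplicity $>k/d$ at the $q^2$ base points of a plane pencil of degree $q$. By B\'ezout's theorem its degree exceeds $qk/d=k\epsilon$. Hence $\bar s$ is a section of $D'$, and it contradicts Step 1.

\smallskip
A very general pencil satisfies Step 2 for all $k$ and for a countable dense set of $A\in U$. Lemma \ref{criterion}, with $t=1/d$, concludes the proof.
\end{proof}

\section{The nef cone of the very general hypersurface}\label{nefcone}

\subsection{Hypersurfaces in $T\times\PP^1$}
We denote by $F$ the class of a fiber of $T\times\PP^1\to\PP^1$.

\begin{lemma}\label{product}
Let $T$, $H$, $U$ be as in Proposition \ref{pencil}, and let $d$ be sufficiently divisible.
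\begin{enumerate}
\item On a very general surface in $|dH+F|$ the class $A-H+\frac1dF$ is nef for all $A\in U$.
\item If $n>0$ is even, on a very general surface in $|dH+nF|$ the class $A+H-\frac ndF$ is nef for all $A\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
A general surface in $|dH+F|$ is the blow-up of $T$ at the base points of a pencil, and $\sum E_i=dH-F$. So (1) restates Proposition \ref{pencil}.

Pull back by a double cover of $\PP^1$ and apply Lemma \ref{special}. We find that $A-H+\frac2dF$ is nef on a very general surface in $|dH+2F|$. The three coefficients of the equation of this surface have no common zero on $T$, so it is a finite double cover of $T$. The covering involution fixes the classes coming from $T$ and sends $F$ to $dH-F$. Hence $A+H-\frac2dF$ is nef too. Pulling back by a cover $\PP^1\to\PP^1$ of degree $n/2$, and using Lemma \ref{special} again, gives (2).
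\end{proof}

\subsection{The nef cone}
We return to the threefold $Y$ and to the notation of Definition \ref{cones}.

\begin{thm}\label{main}
Let $Y$ be a projective threefold with quotient singularities, $H$ an ample divisor on $Y$, and $\cK\subset N^1(Y)$ a closed cone, not necessarily convex, that contains no corner of $\cN_H$. For sufficiently divisible $d$ and a very general $S\in|dH|$,
$$\Nef(S)\cap\cK=\cN_H\cap\cK.$$
\end{thm}

In view of Proposition \ref{inside}, what remains is a local statement at the round classes.

\begin{lemma}\label{round}
Let $\alpha_0\in\cN_H$ be round. There is a surface in some $|dH|$, possibly reducible or nonreduced, on which all classes $\alpha$ close to $\alpha_0$ with $\alpha^2H=0$ are nef.
\end{lemma}

\begin{proof}
Take $G$ with $\alpha_0^2G>0$, by Lemma \ref{square}. For a small rational $\eta>0$ put
$$H_1=H-\eta G,\qquad H_2=H+\eta G,\qquad
\lambda=\lambda(\alpha)=\frac{\alpha^2H_2}{2\,\alpha H_1H_2}.$$
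Here and below $\alpha$ is close to $\alpha_0$ and $\alpha^2H=0$. Then $\lambda>0$ and $\alpha^2H_1=-\alpha^2H_2$. The classes
$$A_1=\alpha/\lambda+H_2,\qquad A_2=\alpha/\lambda-H_1$$
satisfy
\begin{equation}\label{volumes}
A_1^2H_1=H_2^2H_1,\qquad A_2^2H_2=H_1^2H_2.
\end{equation}
Since $\alpha_0$ is round, $\alpha_0HE$ has a positive lower bound on the unit sphere of $\cE$. Moreover $\lambda(\alpha_0)\to0$ as $\eta\to0$. We can thus fix $\eta$ so that the $H_i$ are ample and, for $\alpha=\alpha_0$, the class $A_i$ lies in the interior of $\cN_{H_i}$. Note that $A_1\ne H_2$ and $A_2\ne H_1$.

We now make three choices, in order. By Proposition \ref{inside}, choose a very general $T_1\in|m_1H_1|$ on which $A_1$ is ample.

Next take $m_2$ sufficiently divisible, and very general sections $u,v$ of $m_2H_2$ on $Y$. They restrict to a very general pencil on $T_1$. By \eqref{volumes}, Lemma \ref{product}(1) applies to $(T_1,H_2,A_1)$. With $\sigma=\lambda/m_2$ it says that
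\begin{equation}\label{plus}
\alpha+\sigma F\quad\text{is nef on}\quad\{uz_0=vz_1\}\subset T_1\times\PP^1.
\end{equation}
By Proposition \ref{inside} we may also assume that $A_2$ is ample on $T_2=\{u=0\}$.

Finally take $m$ sufficiently divisible, in particular by $m_1$ and $2m_2$, and put $n=m/m_2$. Let $c_0,\dots,c_n$ be very general sections of $mH_1$ on $Y$; their restrictions to $T_2$ are very general. Consider the surfaces
\begin{align*}
S_1&=\{c_n=0,\ uz_0=vz_1\}\subset Y\times\PP^1_z,\\
S_2&=\Big\{\sum c_i\zeta_0^{n-i}\zeta_1^i=0\Big\}\subset T_2\times\PP^1_\zeta.
\end{align*}
When $c_n$ specializes to a power of the equation of $T_1$, the support of $S_1$ becomes the surface in \eqref{plus}. So $\alpha+\sigma F_z$ is nef on $S_1$, by Lemma \ref{special}. By \eqref{volumes} and Lemma \ref{product}(2), applied to $(T_2,H_1,A_2)$, the class $\alpha-\sigma F_\zeta$ is nef on $S_2$. Both statements hold for all $\alpha$ in one neighborhood of $\alpha_0$ in the quadric.

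Now consider the family of subschemes $X_\tau\subset Y\times\PP^1_z\times\PP^1_\zeta$, $\tau\in\C$, defined by
$$uz_0=vz_1,\qquad z_1\zeta_0=\tau z_0\zeta_1,\qquad\sum c_i\zeta_0^{n-i}\zeta_1^i=0.$$
The fiber $X_0$ is the union of $S_1$, where $\zeta_0=0$, and $S_2$, where $z_1=0$. The classes $\alpha+\sigma(F_z-F_\zeta)$ are nef on both, hence on $X_\tau$ for very general $\tau$. For $\tau\ne0$ the second equation identifies the two projective lines, so $F_z=F_\zeta$ on $X_\tau$. Thus the classes $\alpha$ are nef on $X_\tau$. The projection to $Y$ maps $X_\tau$ onto the surface
$$\sum c_i\,u^i(\tau v)^{n-i}=0,$$
so they are nef on this surface too. It belongs to $|mH_1+nm_2H_2|=|2mH|$.
\end{proof}

\noindent{\em Proof of Theorem \ref{main}.}
The inclusion $\Nef(S)\subset\cN_H$ is clear, since a very general $S$ meets properly a countable family of effective divisors whose rays are dense in $\cE$.

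For the converse, note that classes which are nef on one surface in $|dH|$ are nef on its multiples. By Lemma \ref{special} they are then nef on a very general member of $|jdH|$, for every $j\ge1$.

The intersection of $\cN_H\cap\cK$ with the unit sphere is compact, and its points with $\alpha^2H=0$ are round. Near such a point, every class of $\cP_H$ is the sum of a nearby class on the quadric and a nonnegative multiple of $H$. So Lemma \ref{round} takes care of a neighborhood of the point in $\cP_H$. Finitely many open neighborhoods of this kind cover the part of our compact set that lies on the quadric. Proposition \ref{inside} applies to what is left. It remains to take a common multiple of the finitely many degrees. \qed

\begin{cor}\label{consequences}
Let $d$ be sufficiently divisible and $S\in|dH|$ very general.
\begin{enumerate}
\item If $\rho(Y)=2$, then $\Nef(S)=\cN_H$.
\item If $E^2H>0$ for every nonzero $E\in\cE$, then $\Nef(S)=\overline{NE}(S)=\cP_H$. In particular $S$ has no curve of negative self-intersection.
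\item If $\rho(Y)\ge3$ and some class in the interior of $\cP_H$ is not big on $Y$, then the boundary of $\Nef(S)$ contains a nonempty open subset of the quadric $\alpha^2H=0$. In particular $S$ is not a Mori dream space.
\end{enumerate}
\end{cor}

\begin{proof}
(1) It suffices to show that the two extremal rays of $\cN_H$ are nef. By the theorem we need only consider a corner $\alpha$. An isotropic line in a hyperbolic plane is its own orthogonal, so $\alpha\in\cE$. Write $\alpha$ as the limit of a sequence of effective $\Q$-divisors. A curve $C\subset S$ with $\alpha\cdot C<0$ would lie in one of their countably many components $E$. For very general $S$ the curve $E\cap S$ is irreducible, so $\alpha\cdot C$ would be a positive multiple of $\alpha HE\ge0$. This is absurd.

(2) Here $\cE\setminus\{0\}$ lies in the interior of $\cP_H$. So $\cN_H=\cP_H$ and there are no corners. Apply the theorem with $\cK=N^1(Y)$, and recall that $\cP_H$ is self-dual.

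(3) The hypothesis gives $\cP_H\not\subset\cE$. So the dual $\cE^\vee$ of $\cE$ for the form $\alpha\beta H$ is not contained in $\cP_H$. Its interior contains $H$, and therefore meets the boundary of $\cP_H$, necessarily in round classes. Apply the theorem near one of them. A Mori dream space has a polyhedral nef cone \cite{HK}, so $S$ is not one.
\end{proof}

\subsection{Toric threefolds}
Let $Y=\PP_\Sigma$ be a projective simplicial toric threefold, with invariant prime divisors $D_1,\dots,D_n$. These generate $\cE$, so that $\cN_H$ can be read off from the fan and the polytope of $H$.

Suppose that $\Sigma$ contains two opposite rays. The quotient by the corresponding one-parameter subgroup is a rational map onto a toric surface, and it is regular along the closure of a general orbit. Pulling back a very ample system, we obtain a linear system without fixed components, of some class $D$. This class has degree zero on the orbit closures, so it is not big. On a general ample surface the system has finite base locus and defines a generically finite map, so $D^2H>0$. Theorem \ref{main} and Corollary \ref{consequences} now give:

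\begin{thm}
Let $\PP_\Sigma$ be a projective simplicial toric threefold, $H$ an ample divisor, and $\delta>0$. Let $d$ be sufficiently divisible and $S\in|dH|$ very general. A class $\alpha$ with $\alpha HD_i\ge\delta\|\alpha\|$ for all $i$ is nef on $S$ if and only if $\alpha^2H\ge0$. If $\rho(\PP_\Sigma)=2$ one can take $\delta=0$. If $\rho(\PP_\Sigma)\ge3$ and $\Sigma$ contains two opposite rays, the nef cone of $S$ is not polyhedral.
\end{thm}

\begin{remark}
Let $Y$ be the blow-up of $\PP^3$ at a point, with hyperplane class $L$ and exceptional divisor $E$, and let $H=aL-bE$ with $a>b>0$. Then the nef cone of $S$ is spanned by $L$ and $L-\sqrt{a/b}\,E$. Irrational rays thus occur already for this toric Fano threefold; for pluri-anticanonical surfaces the second ray is $L-\sqrt2\,E$.
\end{remark}

\bigskip\frenchspacing

\end{document}
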